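\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\Z{{\bf Z}}
\newcommand\Q{{\bf Q}}
\newcommand\R{{\bf R}}
\newcommand\C{{\bf C}}
\newcommand\E{{\bf E}}
\newcommand\G{\Gamma}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title{Uniform Growth of Abelian by Finite Groups and the Gap Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a ball of radius $n$ in a virtually abelian group of rank $h$
has at least $(n/h^C)^h$ elements, for an absolute constant $C$ and any
generating set. It follows that Grigorchuk's Gap Conjecture, with a positive
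exponent, holds for all groups of infinite virtual first Betti number. For
left orderable groups it holds with every exponent below $1/3$.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Milnor and Wolf, \cite{M, W}, a finitely generated solvable
group grows exponentially unless it is virtually nilpotent. Alperin, \cite{A},
showed that for polycyclic groups the exponential side of this alternative is
uniform in the generating set, and Osin, \cite{O}, showed this for all solvable
groups. The polynomial side raises its own question of uniformity. A virtually
abelian group of rank $h$ has about $n^h$ elements of length at most $n$ once
$n$ is large. How large must $n$ be when the generators are badly chosen?
Passing to the abelian subgroup by Schreier's method costs a factor equal to
its index, which may be $h!$ or more. This factor is present in the general
estimates of Lyons, Mann, Tessera and Tointon, \cite{LMTT}.

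We show that a power of $h$ is enough. There is an absolute constant $C$ such
that the ball of radius $n$ always has at least $(n/h^C)^h$ elements (Theorem
\ref{abelian}). The group $\Z^h$ shows that this is best possible apart from
the value of $C$. We deduce that a bound $\exp(cn^\alpha)$ on the growth of a
polycyclic by finite group, with $\alpha<1/C$, bounds its Hirsch length in
terms of $c$ and $\alpha$ alone. For polycyclic groups any $\alpha<1/3$ will do
(Theorem \ref{poly}).

The reason for wanting such estimates is Grigorchuk's Gap Conjecture,
\cite{G2}. It says that a group growing more slowly than $\exp(n^{1/2})$ is
virtually nilpotent; its weak form asks for some positive exponent in place of
$1/2$. The conjecture holds for residually nilpotent groups, \cite{G1, LM}. For
residually solvable groups, and hence for left orderable groups, \cite{G2}, the
exponents below $1/6$ are due to Wilson, \cite{Wi}, and those below $1/4$ to
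Eberhard and Maini, \cite{EM}. Large simple sections are the obstacle to going
further. Eberhard, Maini, Sabatini and Tracey, \cite{EMST}, obtain the weak
form for residually finite groups assuming Babai's conjecture on the diameters
of finite simple groups, and that conjecture is also assumed in part of
\cite{G3}. Our results are unconditional, and allow arbitrary finite quotients.
We prove the weak form for every group whose subgroups of finite index have
unbounded first Betti numbers, and for every group whose infinite finitely
generated subgroups virtually map onto $\Z$. For left orderable groups we
improve $1/4$ to $1/3$.

The proof never produces a short element of the abelian subgroup, and so needs
no diameter bound for the finite quotient. We let the group act on $\R^h$ and
guess the first step of a random walk from its final position. The quality of
the guess is a lower bound for the entropy gained at each step. This use of
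harmonic cocycles comes from \cite{EK, BDKY}, and especially from Ozawa's proof
of Gromov's theorem, \cite{Oz, EO}, where a weakly mixing representation makes
the guess better than in any fixed dimension. Here the representation has finite
image. What we add is a quantitative form of the argument, and a proof that
every finite group of rational $h\times h$ matrices mixes its tensor square in
time polynomial in $h$.

\section{Growth and Entropy}

Generating sets $S$ are finite and symmetric, and $k=|S|$. We write $|g|$ for
word length and $\beta_n=\beta_n(S,\G)$ for the number of elements of length at
most $n$. This number does not increase on passing to a quotient, or to the
subgroup generated by part of $S$. Let $s_1,s_2,\dots$ be independent uniform
elements of $S$, let $X_t=s_1\cdots s_t$, and let $H_t$ be the entropy of $X_t$,
with natural logarithms.

\begin{lemma}\label{upper}
Let $\G$ be infinite, let $n\ge1$, and put $L=\log(2\beta_n)$. If $t\le n^2/(4L)$
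then $H_t\le 2L+1$. If $t\le n^2/(8L^2)$ then $H_t\le L+1$.
\end{lemma}

\begin{proof}
The Carne-Varopoulos inequality, \cite{Ca}, says that $X_t=x$ with probability
at most $2\exp(-|x|^2/2t)$. Hence $\E|X_t|^2\le 2t(H_t+1)$. Let $j(x)$ be the
least $j\ge1$ with $|x|\le jn$, so that $j(x)\le 1+|x|^2/n^2$. Since
$\beta_{jn}\le\beta_n^j$ we have $\sum_x e^{-Lj(x)}\le1$, and Gibbs' inequality
gives
$$H_t\le L\,\E j(X_t)\le L+\frac{2tL}{n^2}(H_t+1).$$
The first assertion follows. Since $L\ge1$, in the second case we already know
that $H_t+1\le 2L+2\le 4L$, and substituting this on the right gives the result.
\end{proof}

Let $\rho$ be a finite dimensional representation of $\G$ with finite image,
equipped with an invariant inner product. The operator
$\Delta=\sum_{s\in S}(1-\rho(s))$ satisfies
$\langle\Delta v,v\rangle=\frac12\sum_s\|\rho(s)v-v\|^2$, so its kernel is the
space of fixed vectors. Let $\lambda(S,\rho)$ be the minimum of $1$ and the
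non-zero eigenvalues of $\Delta$. It depends only on which complex irreducible
representations occur in $\rho$. Replacing $S$ by its image in a quotient
through which $\rho$ factors does not increase it.

\begin{proposition}\label{lower}
There is an absolute constant $c_0$ with the following property. Let $\G$ act by
affine isometries on a Euclidean space $V$ of dimension $h\ge1$. Suppose that
the linear part $\pi$ has finite image and that the translations in $\G$ span
$V$. Put $\lambda=\lambda(S,\End V)$ and $T=hk/\lambda+h^4k^6$. Then for all
$t\ge1$,
$$H_t\ge\frac h2\log\frac{t}{c_0T}.$$
\end{proposition}

\begin{proof}
Write $gv=\pi(g)v+b(g)$, so that $b(gg')=b(g)+\pi(g)b(g')$. If $v$ is fixed by
$\pi$ then $g\mapsto\langle b(g),v\rangle$ is a homomorphism. As $S$ is
symmetric, $\sum_s b(s)$ is therefore orthogonal to the fixed vectors, and
equals $\Delta u$ for some $u$. Moving the origin to $u$, we may assume that
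$\E b(s_1)=0$.

Let $B=\E\, b(s_1)b(s_1)^{\top}$, and let $\bar B$ be the average of its
conjugates under the finite group $\pi(\G)$. A vector in the kernel of $\bar B$
is orthogonal to every $\pi(g)b(s)$, hence to every $b(g)$, hence is zero. So
$\bar B$ is positive definite, and it commutes with $\pi$. Replacing $b$ by
$(h\bar B)^{-1/2}b$ we arrange that $\bar B=I/h$. Then $\tr B=1$ and
$\|b(s)\|^2\le k$ for $s\in S$.

The sum $b(X_t)=\sum_{i\le t}\pi(X_{i-1})b(s_i)$ is a martingale. Its covariance
is $\sum_{i<t}M^iB$, where $M(A)=\E\,\pi(s_1)A\pi(s_1)^{-1}$. For the trace inner
product, $M$ is self-adjoint and $\bar B$ is the projection of $B$ to the fixed
space of $M$. The other eigenvalues of $M$ lie in $[-1,1-\lambda/k]$. Since
$\|\bar B\|^2=1/h$ and $\|B\|\le\tr B=1$,
\begin{equation}\label{var}
\sum_{i<t}\langle B,M^iB\rangle\le\frac th+\frac k\lambda\le\frac{t+T}{h}.
\end{equation}

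Let $P$ be the joint law of $(s_1,X_t)$ and $P'$ the product of its marginals.
The relative entropy of $P$ with respect to $P'$ is the mutual information
$H_t-H_{t-1}$. By the variational formula for relative entropy,
$$H_t-H_{t-1}\ge\theta\,\E_PF-\log\E_{P'}e^{\theta F}$$
for any function $F$ and real $\theta$. We take $F(s,x)=\langle b(s),b(x)\rangle$
and $\theta=h/(t+T)$, and suppose $t\ge T$.

Under $P$ we have $b(X_t)=b(s_1)+\pi(s_1)b(s_2\cdots s_t)$, so $\E_PF=\tr B=1$.
Under $P'$ the mean of $F$ is zero, and $\E_{P'}F^2$ is the left side of
(\ref{var}), so is at most $1/\theta$. Also, given $s$, the variable $F$ is a sum
of $t$ martingale differences bounded by $k$. By Azuma's inequality
$|F|\ge uk\sqrt t$ has probability at most $2e^{-u^2/2}$. Put
$\epsilon=\theta k\sqrt t\le hk/\sqrt t\le1$. From
$e^x\le1+x+x^2/2+|x|^3e^{|x|}$ we get
$\E_{P'}e^{\theta F}\le1+\theta/2+c\epsilon^3$, with $c$ absolute. Thus
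$$H_t-H_{t-1}\ge\frac{h}{2(t+T)}-\frac{c\,h^3k^3}{t^{3/2}}\qquad(t\ge T).$$
Summing, and using $T\ge h^4k^6$, gives $H_t\ge\frac h2\log(t/3T)-3ch$ for
$t\ge T$. This proves the proposition, which is trivial for $t<T$ if $c_0\ge1$.
\end{proof}

\section{Finite Linear Groups}

In this section $G$ is a finite subgroup of $GL(V)$, where $V=\Q^h$, and $S$
generates $G$. We bound $\lambda(S,\End V)$ from below, first for solvable $G$
and then in general.

For a unitary representation $\sigma$ of a finite group $K$, let
$\kappa(K,\sigma)$ be the least number such that, for every generating set $Y$
of $K$, every vector $v$ lies within $\kappa\max_{y\in Y}\|\sigma(y)v-v\|$ of a
fixed vector. Isomorphic unitary representations are unitarily equivalent, so
$\kappa$ depends only on the isomorphism class of $\sigma$. It does not increase
on passing to a subrepresentation.

\begin{lemma}\label{induced}
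If $K$ has index $m$ in $G$ and $\kappa=\kappa(K,\sigma)$, then
$\lambda(S,\Ind_K^G\sigma)^{-1}\le 2m^2(1+3\kappa)^2$.
\end{lemma}

\begin{proof}
A vector is a function $v$ on $G$ with $v(yg)=\sigma(y)v(g)$ for $y\in K$, and
$\|v\|^2=\sum_{Kg}|v(g)|^2$. Let $v$ be a unit eigenvector of $\Delta$ with
eigenvalue $\mu>0$. Then $\sum_s\sum_{Kg}|v(gs)-v(g)|^2=2\mu$. Choose a
Schreier transversal $R$ and put $\delta=\sqrt{2m\mu}$. Each $r\in R$ is reached
from $1$ along fewer than $m$ distinct edges of the coset graph, so
$|v(r)-v(1)|\le\delta$. For a Schreier generator $y=rsr'^{-1}$ of $K$ we have
$\sigma(y)v(r')=v(rs)$, so $|\sigma(y)v(1)-v(1)|\le3\delta$. Hence $v(1)$ is
within $3\kappa\delta$ of a $K$-fixed vector $w$. The constant function $w$ is
fixed by $G$, so is orthogonal to $v$, and
$1\le\|v-w\|^2\le m(1+3\kappa)^2\delta^2$.
\end{proof}

Suppose that every irreducible constituent of $V\otimes\C$ occurs in one of the
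modules $\Ind_{K_i}^GU_i$, where $K_i$ has index $m_i$. By Mackey's formula,
every constituent of $\End V\otimes\C$ then occurs in a module induced from
$$\sigma_{ijg}=U_i\otimes\overline{gU_j}\quad\text{on}\quad K_i\cap gK_jg^{-1},$$
a subgroup of index at most $m_im_j$. Writing $\kappa_{ijg}$ for the constant of
$\sigma_{ijg}$, we obtain
\begin{equation}\label{mackey}
\lambda(S,\End V)^{-1}\le\max_{i,j,g}\ 2(m_im_j)^2(1+3\kappa_{ijg})^2.
\end{equation}
We shall use two facts about roots of unity. If an eigenvalue of a rational
$d\times d$ matrix has finite order $e$, then $\varphi(e)\le d$; so $e\le2d^2$,
and also $e=O(d\log 2d)$. A root of unity of order $e>1$ is at distance at
least $4/e$ from $1$.

\begin{lemma}\label{solvkappa}
Let $K$ be solvable of order at most $2^L$, with $L\ge2$. Suppose every
eigenvalue other than $1$ of every $\sigma(y)$ is at distance at least $\eta$
from $1$. Then $\kappa(K,\sigma)\le\eta^{-1}\exp(O(\log^2L))$.
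\end{lemma}

\begin{proof}
The derived length $r$ of $K$ is $O(\log L)$, \cite{Gl}. Let a subgroup $N$ be
generated by words of length at most $\ell$ in $Y$. Consider the subgroup
generated by the conjugates of the commutators of these words by products of at
most $i$ of them and their inverses. It increases strictly with $i$ until it
equals $N'$, and so reaches $N'$ with $i\le L$. By induction $K^{(j)}$ has a
generating set $Y_j$ of words of length at most $(4+2L)^j$, and we can take
$|Y_j|\le L$.

Let $\Pi_j$ be the projection to the vectors fixed by $K^{(j)}$; it commutes
with $K$. Let $v$ be moved at most $\delta$ by each element of $Y$, and put
$v_j=(\Pi_{j+1}-\Pi_j)v$. On the range of $\Pi_{j+1}-\Pi_j$ the group $K^{(j)}$
acts by non-trivial linear characters. Therefore
$$\eta^2\|v_j\|^2\le\sum_{y\in Y_j}\|\sigma(y)v_j-v_j\|^2\le L(4+2L)^{2j}\delta^2.$$
Since $v-\Pi_0v=\sum_{j<r}v_j$, the lemma follows.
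\end{proof}

\begin{lemma}\label{order}
A finite solvable primitive subgroup $K$ of $GL_d(\Q)$ has
$\log|K|=O(\log^22d)$.
\end{lemma}

\begin{proof}
Let $A$ be a maximal abelian normal subgroup. By Clifford's theorem it spans a
field, so it is cyclic, of order $e$ with $\varphi(e)\le d$. Its centralizer $B$
has index at most $d$. The Fitting subgroup $F$ of $B$ has center $A$. If $F$
had class $c\ge3$, then $\gamma_{c-1}(F)A$ would be a larger abelian normal
subgroup of $K$; so $c\le2$. A complex irreducible constituent of the natural
representation of $F$ is faithful on $A$, so its character vanishes off $A$.
Hence $|F:A|\le d^2$ and $|F|\le2d^4$. As $F$ contains its centralizer in $B$,
we have $|B|\le|F|\,|{\rm Aut}\,F|\le|F|^{1+\log_2|F|}$.
\end{proof}

\begin{proposition}\label{solvgap}
If $G$ is solvable then $\lambda(S,\End V)^{-1}=O_\epsilon(h^{4+\epsilon})$ for
every $\epsilon>0$.
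\end{proposition}

\begin{proof}
Each rational irreducible summand of $V$ is induced from a primitive rational
module $U_i$, of dimension $d_i$ with $m_id_i\le h$. By Lemma \ref{order},
$\sigma_{ijg}$ factors through a solvable group of order $\exp(O(\log^22h))$.
Its eigenvalues are products of two roots of unity, of orders $O(d_i\log2h)$ and
$O(d_j\log2h)$. Lemma \ref{solvkappa} gives $\kappa_{ijg}\le d_id_jh^{o(1)}$, and
we apply (\ref{mackey}).
\end{proof}

We turn to arbitrary $G$. If a finite group $K$ acts projectively on a complex
space $W$, then it acts linearly on $\End W$. Let $w(W)$ be the least size of a
$K$-invariant spanning set of $\End W$. This number is submultiplicative for
tensor products, and does not increase on passing to a subgroup or to an
invariant subspace. A signed permutation module of degree $N$ has $w\le2N^2$.

\begin{lemma}\label{simple}
There is an absolute constant $C_0$ with the following property. Let $E$ be a
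finite quasisimple group acting faithfully and irreducibly on a complex space
$U$ of dimension $e$. Let $A$ be the group of automorphisms of $E$ which fix the
character of $U$. Then there are a subgroup $Q$ and an irreducible constituent
$J$ of $U|_Q$, of multiplicity $m<e$, such that
\begin{enumerate}
\item the orbit of $(Q,J)$ under $A$ has at most $(e/m)^{C_0}$ members;
\item $\End J$ has a spanning set of size at most $(e/m)^{C_0}$ which is
invariant under the stabilizer of $(Q,J)$.
\end{enumerate}
\end{lemma}

Here $J$ is taken up to isomorphism. The stabilizer acts on $\End J$ because
$\End J$ is a quotient of the group algebra of $Q$.

\begin{proof}
We use the classification of finite simple groups. The center of $E$ consists of
scalars of determinant $1$, so has order at most $e$. Suppose $E/Z(E)$ belongs to
a fixed finite list, or is of Lie type and bounded rank. Then $|E|\le e^{O(1)}$,
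by the bounds of Landazuri and Seitz, \cite{LaS}. We take $Q=E$, $J=U$, and $E$
itself as the spanning set. There remain the classical groups of large rank and
the alternating groups of large degree.

Suppose $E$ is classical, with natural module of large dimension $n$ over the
field of order $q$; odd dimensional orthogonal groups in characteristic two are
regarded as symplectic. Then $E$ is a quotient of $SL$, $SU$, $Sp$ or $Spin$. We
follow the method of \cite{LaS}. Let $Q$ be the unipotent radical of the
stabilizer of a singular line (of any line, for $SL$), and let $L$ be the derived
group of a Levi factor. Then $|Q|\le q^n$, and $Q$ has at most $2q^n$ images
under $A$. The group $L$ is quasisimple and classical of dimension at least
$n-2$, and $Q=[Q,L]$. Either $Q$ is abelian, or it is a Heisenberg group whose
non-linear characters have degree $q^{(n-2)/2}$. Let $J$ be any non-trivial
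constituent of $U|_Q$. If $J$ is linear then $L$ does not fix it, and its
$L$-orbit has at least $q^{n/4}$ members, since by \cite{LaS} this is a lower
bound for the degree of a non-trivial representation of $L$. The conjugates of
$J$ under $L$ all have multiplicity $m$. So $e/m\ge q^{n/4}$, whether or not $J$
is linear. The orbit of $(Q,J)$ has at most $2q^{2n}$ members, and the image of
$Q$ is the required spanning set.

Suppose $E/Z(E)=\Alt(n)$ with $n$ large, so that $e\ge n-1$. We take $Q=E$ and
$J=U$. The inner automorphisms have index at most $2$ in $A$, so it is enough to
show that $w(U)\le e^{O(1)}$.

If $E=\Alt(n)$, then $U$ lies in the irreducible $\Sym(n)$-module of a partition
$\nu$, of degree $f^\nu\le2e$. Let $a_i=\nu_i-i$ and $b_i=\nu_i'-i$ be the
Frobenius coordinates of $\nu$. The diagram of $\nu$ is built by adding in turn
horizontal strips of size $a_i+1$ and vertical strips of size $b_i$. By Pieri's
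rule $U$ lies in a signed permutation module of degree
$n!/\prod(a_i+1)!\,b_i!$. Larsen and Shalev, \cite[Theorem 2.2]{LS}, prove that
$(n-1)!/\prod a_i!\,b_i!=(f^\nu)^{1+o(1)}$ as $n\to\infty$, uniformly for
$f^\nu>1$. Hence $w(U)\le e^{O(1)}$.

If $E$ is the double cover, we use Schur's theory; see \cite{St}. The module $U$
lies in a spin module of a double cover of $\Sym(n)$, indexed by a partition
$\nu_1>\dots>\nu_l$ of $n$. That module has degree
$2^{\lfloor(n-l)/2\rfloor}g_\nu\le2e$, where $g_\nu$ is the positive integer
$$g_\nu=N\prod_{i<j}\frac{\nu_i-\nu_j}{\nu_i+\nu_j},\qquad N=\frac{n!}{\prod\nu_i!}.$$
Moreover $U$ occurs in $D\otimes M^\nu$, where $M^\nu$ is the Young permutation
module of degree $N$ and $D$ is the spinor module of the Clifford algebra on
$2\lceil n/2\rceil$ generators. Conjugation permutes the monomials in these
generators up to sign, so $w(D)\le2^{n+2}$. Since $l\le\sqrt{2n}$ we have
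$e\ge2^{n/3}$. For each $i$,
$$\prod_{j>i}\frac{\nu_i+\nu_j}{\nu_i-\nu_j}\le\prod_{0<a<\nu_i}\frac{\nu_i+a}{\nu_i-a}\le4^{\nu_i},$$
so $N\le4^ng_\nu\le2e^7$. Thus $w(U)\le2^{n+2}N^2\le e^{O(1)}$.
\end{proof}

\begin{lemma}\label{weight}
There is an absolute constant $C_1$ such that, if a finite group $K$ acts
projectively on $W=\C^d$, then there are a subgroup $H$ and a non-zero
$H$-invariant subspace $W'$ with $|K:H|\,w(W')\le d^{C_1}$. Here $w(W')$ is
computed for $H$.
\end{lemma}

\begin{proof}
Let $f(W)$ be the least value of $|K:H|\,w(W')$. Intersecting subgroups shows
that $f(W_1\otimes W_2)\le f(W_1)f(W_2)$. We take $C_1=\max(3,2C_0)$ and use
induction on $d$, the case $d=1$ being trivial. Only the image in $PGL(W)$
matters, so we may assume $K\subset SL(W)$. If $W$ is reducible we pass to a
summand. If it is imprimitive with $m$ blocks, we pass to the stabilizer of one
block and get $f(W)\le m(d/m)^{C_1}$. So let $W$ be primitive.

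Let $Z$ be the center of $K$ and $N/Z$ a minimal normal subgroup of $K/Z$. By
Clifford theory $W=W_1\otimes W_2$, where $K$ acts projectively on both factors,
$N$ is irreducible on $W_1$, and $\dim W_1>1$. If $\dim W_2>1$ we are done by
induction. So let $N$ be irreducible on $W$.

Suppose $N/Z$ is an elementary abelian $p$-group. The character of $N$ vanishes
off $Z$, so $|N:Z|=d^2$ and $p\le d$. The scalar multiples $y$ of elements of $N$
with $y^p=1$ form an invariant spanning set of $\End W$, of size $pd^2\le d^3$.

Otherwise $N=ZE_1\cdots E_r$, where the $E_i$ are commuting quasisimple groups
permuted transitively by $K$. Then $W=U_1\otimes\dots\otimes U_r$ and $d=e^r$.
Choose $(Q_1,J_1)$ for $E_1$ by Lemma \ref{simple}, and for each $i$ choose a
$K$-conjugate $(Q_i,J_i)$ of it in $E_i$. Each $E_i$ contains at most
$(e/m)^{C_0}$ such conjugates. So the stabilizer $H$ of the set of chosen pairs
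has index at most $(e/m)^{C_0r}$. It normalizes $Q_1\cdots Q_r$ and preserves the
isotypic component of $J=J_1\otimes\dots\otimes J_r$. That component is
$J\otimes W''$, where $H$ acts projectively on both factors and
$\dim W''=m^r<d$. Transport the spanning set of $\End J_1$ to each $\End J_i$. By
its invariance $H$ permutes these sets, so their tensor products show that
$w(J)\le(e/m)^{C_0r}$. By induction
$$f(W)\le|K:H|\,w(J)f(W'')\le(e/m)^{2C_0r}m^{C_1r}\le d^{C_1}.\qedhere$$
\end{proof}

\begin{proposition}\label{gap}
There is an absolute constant $C_2$ such that $\lambda(S,\End V)\ge h^{-C_2}$ for
every finite subgroup $G$ of $GL_h(\Q)$, $h\ge2$, and every generating set $S$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{weight} to each irreducible constituent $W_i$ of $V\otimes\C$.
We get a subgroup $K_i$ and a $K_i$-submodule $U_i$ of $W_i$ with
$m_iw(U_i)\le h^{C_1}$. By Frobenius reciprocity $W_i$ occurs in $\Ind U_i$. In
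view of (\ref{mackey}), it remains to bound $\kappa$ for $\sigma=\sigma_{ijg}$.

The module $\End\sigma$ has an invariant spanning set of size $N\le h^{2C_1}$, so
it embeds in a permutation module of degree $N$. If each generator moves a vector
of that module by at most $\delta$, then its coordinates on any orbit differ by
at most $N\delta$. Hence $\End\sigma$ has constant at most $N^{3/2}$.

Let $v$ be a unit vector of $\sigma$, orthogonal to the fixed vectors and moved
at most $\delta$ by each generator. Suppose $8N^{3/2}\delta\le1$. The projection
$vv^*$ is moved at most $2\delta$, so it lies within $1/4$ of its average $A$, in
the Hilbert-Schmidt norm. Thus the invariant Hermitian operator $A$ has exactly
one eigenvalue which is at least $3/4$. A unit eigenvector $u$ for it spans an
invariant line, and $|\langle u,v\rangle|^2\ge1/2$. The character $\chi$ of this
line is therefore non-trivial. For a generator $y$ with $\chi(y)\ne1$ we have
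$|\chi(y)-1|\,|\langle u,v\rangle|\le\delta$. But $\chi(y)$ is a product of two
roots of unity of order at most $2h^2$, so $|\chi(y)-1|\ge h^{-4}$ and
$\delta\ge h^{-4}/2$. This proves that $\kappa_{ijg}\le8N^{3/2}+2h^4$.
\end{proof}

\section{Abelian By Finite}

Let $\G$ be finitely generated, with a normal subgroup $\Lambda\cong\Z^h$ of
finite index. Put $V=\Lambda\otimes\R$. Since $H^2(\G/\Lambda,V)=0$, the
inclusion of $\Lambda$ in $V$ extends to a cocycle on $\G$. So $\G$ acts on $V$
by affine isometries, for a suitable inner product, as in Proposition
\ref{lower}. The linear part is a finite subgroup of $GL_h(\Z)$, and has order at
most $(2h)!$ by Minkowski's theorem. For lower bounds on growth we may replace
$\G$ by its image in the affine group, and we do so in both proofs below.

\begin{theorem}\label{solvable}
For each $\epsilon>0$ there is a constant $c_\epsilon$ such that, if $\G$ is
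solvable and virtually $\Z^h$, $h\ge1$, then $\beta_n(S,\G)\ge2^h$ whenever
$n\ge c_\epsilon|S|^3h^{3+\epsilon}$.
\end{theorem}

\begin{proof}
By Proposition \ref{solvgap}, the number $T$ of Proposition \ref{lower} is
$O_\epsilon(k^6h^{5+2\epsilon})$. So for suitable $c_\epsilon$ the integer
$t=\lfloor n^2/8h\rfloor$ exceeds $e^{10}c_0T$, and $H_t>5h$. If $\beta_n<2^h$
then $L=\log(2\beta_n)\le2h$, and Lemma \ref{upper} gives $H_t\le2L+1\le5h$, a
contradiction.
\end{proof}

\begin{theorem}[Uniform Polynomial Growth]\label{abelian}
There is an absolute constant $C\ge3$ such that, for every group $\G$ which is
virtually $\Z^h$, $h\ge1$, every finite generating set $S$ and every $n\ge1$,
$$\beta_n(S,\G)\ge\Bigl(\frac{n}{h^C}\Bigr)^h.$$
\end{theorem}

\begin{proof}
We may assume $h\ge2$. Put $n_0=(2h)!$, so that $\log_2n_0\le2h^2$.

We first discard generators. Start from the trivial subgroup, and adjoin an
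element of $S$ whenever this enlarges either the linear part or the span of the
translations. This stops after at most $h+2h^2$ steps, at a subgroup $\G_0$ whose
translations span a subspace $V_0$. Then $\G_0$ has the same linear part as $\G$,
and each $s\in S$ differs from an element of $\G_0$ by a translation in $V_0$. So
$\G\subset V_0\G_0$, which forces $V_0=V$. Replacing $\G$ by $\G_0$ we may assume
$k\le6h^2$. By Proposition \ref{gap}, $T\le h^{O(1)}$.

Let $n\le n_0$. We may assume $\beta_n<n^h$, so that $L=\log(2\beta_n)\le3h^3$. We
may also assume $n\ge9h^3$. Put $t=\lfloor n^2/72h^6\rfloor\ge n^2/144h^6$. Lemma
\ref{upper} and Proposition \ref{lower} give
$$L+1\ge H_t\ge\frac h2\log\frac{n^2}{144h^6c_0T}.$$
Hence there is an absolute constant $C_3$ with $\beta_n\ge(n/h^{C_3})^h$ for all
$n\le n_0$. The range $n_0<n\le2n_0$ follows, at the cost of a factor $2^h$.

Let $n>2n_0$, and let $A$ be the set of translations of length at most $2n_0$.
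The translation subgroup has index at most $n_0$. So it is generated by $A$, and
$|A|\ge\beta_{n_0}/n_0$ by the pigeonhole principle. Choose a basis
$a_1,\dots,a_h$ of $V$ from $A$ whose determinant is as large as possible in
absolute value. By Cramer's rule the elements of $A$ have all their coordinates
in $[-1,1]$. Put $m=\max(1,\lfloor n/6hn_0\rfloor)\ge n/12hn_0$. The sets
$A+3\sum j_ia_i$, for integers $0\le j_i<m$, are disjoint and lie in the ball of
radius $n$. Thus
$$\beta_n\ge\frac{m^h\beta_{n_0}}{n_0}\ge\Bigl(\frac{n}{12h\cdot h^{C_3}\cdot4h^2}\Bigr)^h.\qedhere$$
\end{proof}

\section{Polycyclic}

From now on $C$ is the constant of Theorem \ref{abelian}.

\begin{theorem}[Polycyclic Gap]\label{poly}
Let $\G$ be generated by $S$, and suppose that $\log\beta_n(S,\G)\le cn^\alpha$
for all $n\ge1$. Assume either that $\G$ is polycyclic by finite and
$\alpha<1/C$, or that $\G$ is polycyclic and $\alpha<1/3$. Then the Hirsch length
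of $\G$ is bounded in terms of $c$ and $\alpha$ alone.
\end{theorem}

\begin{proof}
By Wolf's theorem $\G$ has a torsion free nilpotent normal subgroup $N$ of finite
index. Let $d$ be the rank of $N/N'$; we may assume $d\ge1$. The quotient $\G/N'$
is virtually $\Z^d$. In the first case Theorem \ref{abelian}, with
$n=\lceil2d^C\rceil$, gives $d\log2\le c(3d^C)^\alpha$. In the second case
$|S|\le e^c$, and Theorem \ref{solvable} gives
$d=O_{c,\epsilon}(d^{(3+\epsilon)\alpha})$. Either way $d$ is bounded.

Let $K$ be the kernel of the action of $\G$ on $(N/N')\otimes\Q$. Its index is at
most $(2d)!$, so it is generated by words of length at most $\ell=2(2d)!$. It
acts trivially on each $(\gamma_iN/\gamma_{i+1}N)\otimes\Q$, and hence
centralizes the factors of the series formed by the isolators of the $\gamma_iN$
in $N$. So some term of the upper central series of $K$ contains $N$ and has
finite index. By Baer's theorem, \cite[14.5.1]{R}, some term of the lower central
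series of $K$ is finite. The Hirsch length of $\G$ is therefore $\sum r_i$, where
$r_i\le d^i$ is the rank of $\gamma_iK/\gamma_{i+1}K$.

We finish with the argument of \cite{G1, LM}. Let $I$ be the augmentation ideal
of $\Q K$. By \cite{Q}, the series $\sum\dim(I^n/I^{n+1})z^n$ equals
$\prod(1-z^i)^{-r_i}$. If $r_n>0$ then $r_i>0$ for all $i\le n$, so
$\dim I^n/I^{n+1}$ is at least the number $p(n)$ of partitions of $n$. The words
of length at most $n$ in the generators of $K$ span $\Q K/I^{n+1}$. Hence
$\log p(n)\le c(\ell n)^\alpha$. As $\log p(n)$ is of order $\sqrt n$ and
$\alpha<1/2$, this bounds $n$, and with it $\sum r_i$.
\end{proof}

\section{Indicable}

Say that a finitely generated group is {\it $\alpha$-slow} if
$\log\beta_n=O(n^\alpha)$. This does not depend on the generators, and it passes
to quotients and to finitely generated subgroups. We use the following form of
Milnor's lemma, \cite{M, Ro}: in a finitely generated group of subexponential
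growth, a normal subgroup with virtually solvable quotient is finitely generated.

\begin{theorem}\label{betti}
Let $\G$ be $\alpha$-slow, with $\alpha<1/C$. Then the first Betti numbers of the
subgroups of finite index in $\G$ are bounded. Moreover $\G$ has a finitely
generated normal subgroup $N$ such that $\G/N$ is virtually nilpotent and no
subgroup of finite index in $N$ maps onto $\Z$.
\end{theorem}

\begin{proof}
By Theorem \ref{poly}, the polycyclic by finite quotients of $\G$ have bounded
Hirsch length. If $K$ has finite index and $K_0$ is its normal core, then
$\G/K_0'$ is such a quotient, of Hirsch length $b_1(K_0)\ge b_1(K)$. This proves
the first statement.

Let $\G/N$ be a polycyclic by finite quotient of greatest Hirsch length. It is
virtually nilpotent by Wolf's theorem, and $N$ is finitely generated. If a
subgroup of finite index in $N$ maps onto $\Z$, then so does a characteristic
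one, $N_0$. But then $\G/N_0'$ is polycyclic by finite of greater Hirsch length.
\end{proof}

\begin{corollary}
Let $\G$ be $\alpha$-slow, with $\alpha<1/C$. If every infinite finitely generated
subgroup of $\G$ virtually maps onto $\Z$, or if $\G$ is residually a torsion free
linear group, then $\G$ is virtually nilpotent.
\end{corollary}

\begin{proof}
Take $N$ as in Theorem \ref{betti}. In the first case $N$ is finite. In the second
case, a linear quotient of $\G$ is virtually nilpotent, by \cite{T} and the
Milnor-Wolf theorem. The image of $N$ in it does not virtually map onto $\Z$, so
is finite, and is trivial if the quotient is torsion free. Hence $N=1$.
\end{proof}

In the same way, the weak Gap Conjecture for all groups follows from the single
statement that, for some $\alpha>0$, every infinite $\alpha$-slow group virtually
maps onto $\Z$. It is enough to know this for just infinite groups, since an
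infinite $N$ would have a just infinite quotient. Reductions of this kind are
discussed in \cite{G2, G3}.

\begin{corollary}
Let $\G$ be $\alpha$-slow, with $\alpha<1/3$. If $\G$ is left orderable, or
locally indicable, or residually torsion free solvable, then it is virtually
nilpotent.
\end{corollary}

\begin{proof}
By Theorem \ref{poly} there is a polycyclic quotient $\G/N$ of greatest Hirsch
length. By Wolf's theorem it suffices to show that $N=1$. The group $N$ is
finitely generated, so $\G/N'$ is polycyclic, and $N/N'$ must be finite. If $\G$
is locally indicable this gives $N=1$. A left orderable amenable group is locally
indicable, \cite{Mo}, which settles that case. Finally, let $\G/M$ be torsion free
and solvable. It is polycyclic by Milnor's theorem, and so is $\G/(N\cap M)$. By
maximality the image of $N$ in $\G/M$ is finite, hence trivial. If $\G$ is
residually of this kind then $N=1$.
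\end{proof}

\section*{Concluding Remarks}

These results fall short of the Gap Conjecture in two ways. The first is the
exponent. For orderable groups the loss lies in Proposition \ref{solvgap}: a bound
$h^{2+\epsilon}$ in place of $h^{4+\epsilon}$, together with a smaller error term
in Proposition \ref{lower}, would give every exponent below $1/2$. Some such
restriction is necessary, since there are left orderable groups of intermediate
growth, \cite{GM}. The second is that we need translations. The argument says
nothing about torsion groups or simple groups. Theorem \ref{abelian} applies to
every generating set of $\Z^h\rtimes\Sym(h)$, yet we do not know whether balls of
radius $h^{O(1)}$ in $\Sym(h)$ itself must have $2^h$ elements.

The classification of finite simple groups enters only through Lemma
\ref{simple}. It is not needed for Theorem \ref{solvable}, or for any of the
statements with exponent $1/3$.

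\end{document}
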